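# The XY magnetization and mass exponents on $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical XY model on $\mathbb Z^2$ in a small external field $h>0$. At every temperature we determine the magnetization, up to constants, in terms of the zero-field two-point function. Throughout the Berezinskii–Kosterlitz–Thouless phase, including its endpoint, we do the same for the mass. In particular, if the two-point function decays with exponent $\eta$, then

$$\text{magnetization}=h^{\frac{\eta}{4-\eta}+o(1)},\qquad \text{mass}=h^{\frac{2}{4-\eta}+o(1)} .$$

With the recently announced critical value $\eta=1/4$, these exponents are $1/15$ and $8/15$. The proof follows the scheme used by Camia, Garban and Newman for the Ising model, with slow rotations of the spins supplying the finite-volume estimates.

## 1. Introduction

Write $|x|$ for the supremum norm, $\Lambda_n=\{x\in\mathbb Z^2:|x|\le n\}$ and $\partial\Lambda_n=\{x:|x|=n\}$. A configuration assigns an angle $\theta_x\in\mathbb R/2\pi\mathbb Z$ to each $x\in\Lambda_n$. Let

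$$H(\theta)=-\beta\sum_{x\sim y}\cos(\theta_x-\theta_y),\qquad M_n(\theta)=\sum_{x\in\Lambda_n}\cos\theta_x .$$

The XY model in a field $h\ge0$ is the probability measure proportional to $e^{-H+hM_n}\,d\theta$. We denote it by $\langle\cdot\rangle_{n,h}$, and by $\langle\cdot\rangle^\alpha_{n,h}$ when the spins on $\partial\Lambda_n$ are frozen at the angle $\alpha$. The index $h$ is dropped when $h=0$.

By Ginibre's inequalities, $\langle\cdot\rangle_{n,h}$ converges as $n\to\infty$ to a state $\langle\cdot\rangle_h$ that is invariant under the lattice symmetries. Set

$$m(h)=\langle\cos\theta_0\rangle_h,\qquad G(x)=\langle\cos(\theta_0-\theta_x)\rangle .$$

Let $\beta_c$ be the supremum of the $\beta$ for which $G$ decays exponentially. Fröhlich and Spencer [FS] proved that $\beta_c<\infty$. The range $\beta\ge\beta_c$ is the Berezinskii–Kosterlitz–Thouless (BKT) phase.

Our results are expressed through a length that depends only on $h$ and the zero-field model:

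$$V(L)=\langle M_L^2\rangle=\frac12\sum_{x,y\in\Lambda_L}G(x-y),\qquad \xi(h)=\min\{L\ge1:\ h^2V(L)\ge1\}.$$

Throughout, $c$ and $C$ are positive constants depending only on $\beta$, and $f\asymp g$ means $cg\le f\le Cg$.

**Theorem 1.1.** *For every $\beta>0$ and $0<h\le1$,*

$$m(h)\asymp\frac1{h\,\xi(h)^2}.$$

**Theorem 1.2.** *Let $\beta\ge\beta_c$ and $0<h\le1$. Then $m(h)\asymp\sqrt{G(\xi(h)e_1)}$, and for all $|x|\ge\xi(h)$,*

$$c\,m(h)^2e^{-C|x|/\xi(h)}\ \le\ \langle\cos(\theta_0-\theta_x)\rangle_h-m(h)^2\ \le\ C\,m(h)^2e^{-c|x|/\xi(h)} .$$

Thus the mass, meaning the exponential decay rate of the truncated two-point function, is of order $1/\xi(h)$. Neither theorem assumes anything about the asymptotics of $G$. Such asymptotics translate into exponents as follows.

**Corollary 1.3.** *Let $\beta\ge\beta_c$ and $h\searrow0$.*

*(i) If $G(ne_1)=n^{-\eta+o(1)}$, then $m(h)=h^{\eta/(4-\eta)+o(1)}$ and the mass is $h^{2/(4-\eta)+o(1)}$.*

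*(ii) If $G(ne_1)\asymp n^{-1/4}(\log n)^{1/8}$, then $m(h)\asymp (h\log\frac1h)^{1/15}$ and the mass is of order $h^{8/15}(\log\frac1h)^{1/30}$.*

We now turn to earlier work. A power law for $m(h)$ at low temperature was predicted by Berezinskii [Be]. Kosterlitz [Ko] predicted that at $\beta_c$ one has $\eta=1/4$ and $m(h)\approx h^{1/\delta}$ with $\delta=15$. The first of these two values is the subject of a recent preprint.

**Theorem 1.4** (announced in [O1]). *At $\beta=\beta_c$, $G(ne_1)=n^{-1/4+o(1)}$.*

With this input, Corollary 1.3(i) gives $\delta=15$ and the mass exponent $8/15$. The logarithmic correction assumed in (ii) is treated in [O2], and the zero-field magnetization at the center of a critical box in [O3]. None of these preprints is used in our proofs.

The results we know of in a field are one-sided. Mermin's argument [Me] gives $m(h)\le C|\log h|^{-1/2}$, and the complex translations of McBryan and Spencer [MS] give a power-law upper bound. Correlations decay exponentially for every $h>0$, with mass at least of order $h$; see [FR], and also [LT]. To our knowledge, matching bounds were not available for either quantity at any $\beta\ge\beta_c$. For the critical planar Ising model, the analogue of Theorem 1.1 is due to Camia, Garban and Newman [CGN], and the mass exponent to Camia, Jiang and Newman [CJN].

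The key idea of [CGN] is to dominate the system by a box with aligned boundary spins. The GHS inequality then bounds the magnetization of the box by its tangent line at $h=0$, and one optimizes the size of the box. The coefficients of the tangent line are controlled by crossing estimates for FK percolation.

We follow this scheme. In place of GHS we use a comparison between longitudinal and transverse correlations. In place of the crossing estimates we use the fact that, in two dimensions, the spins can be rotated across an annulus at bounded cost. The same fact drives Theorem 1.2: it shows that a field exerts only a bounded torque on a distant boundary, and this rules out long clusters.

We close the introduction with the correlation inequalities we need. Write $\langle F;F'\rangle$ for a covariance.

**Theorem 1.5** ([Gi] for (i); [Du, KPV] for (ii)). *Consider the XY model on a finite graph with nonnegative couplings and a field term $\sum_zh_z\cos\theta_z$, where $h_z\ge0$.*

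*(i) For integer vectors $p,q$, one has $\langle\cos p\cdot\theta\rangle\ge0$ and $\langle\cos p\cdot\theta\,;\cos q\cdot\theta\rangle\ge0$.*

*(ii) $\langle\sin\theta_x\sin\theta_y\rangle$ is nonincreasing in each $h_z$.*

Freezing a spin at $0$ is the limit $h_z\to\infty$, so frozen spins are allowed.

**Corollary 1.6.** *In a box with free boundary or with boundary angle $0$, and with arbitrary fields $h_z\ge0$,*

$$0\le\langle\cos\theta_x;\cos\theta_y\rangle\le\langle\sin\theta_x\sin\theta_y\rangle\le\tfrac12G(x-y).\tag{1.1}$$

*In particular, if the box contains $\Lambda_L$ and carries no field, then for $t\ge0$,*

$$\log\langle e^{tM_L}\rangle\le t\langle M_L\rangle+\tfrac12t^2V(L).\tag{1.2}$$

**Proof.** The first inequality is Theorem 1.5(i). For the third, use (ii) to remove all fields and frozen spins. Rotation invariance leaves $\frac12\langle\cos(\theta_x-\theta_y)\rangle_n$, which increases to $\frac12G(x-y)$.

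The second follows from Ginibre's duplication. Write two independent copies as $\theta=a+b$ and $\theta'=a-b$. Their joint weight is

$$\exp\Big(2\beta\sum_{v\sim w}\cos(a_v-a_w)\cos(b_v-b_w)+2\sum_z h_z\cos a_z\cos b_z\Big).$$

Taking the real part of $\frac12(e^{i\theta_x}-e^{i\theta'_x})(e^{i\theta_y}-e^{i\theta'_y})$ gives

$$\langle\sin\theta_x\sin\theta_y\rangle-\langle\cos\theta_x;\cos\theta_y\rangle=2\,\mathbb E[\cos(a_x+a_y)\sin b_x\sin b_y].$$

Expand the weight. The right side becomes a positive combination of terms

$$\int P(a)\cos(a_x+a_y)\,da\ \int P(b)\sin b_x\sin b_y\,db,$$

where $P(b)$ is a product of factors $\cos(b_v-b_w)$ and $\cos b_z$. The first integral is nonnegative because $P$ has nonnegative Fourier coefficients. The second is nonnegative because $\cos(b_v-b_w)=\cos b_v\cos b_w+\sin b_v\sin b_w$ and $\int_0^{2\pi}\cos^j\sin^k\ge0$.

Finally, (1.1) bounds the second derivative of $t\mapsto\log\langle e^{tM_L}\rangle$ by $V(L)$, which gives (1.2). ∎

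## 2. Proof of the upper bound

The box $\Lambda_{2L}$ is covered by four translates of $\Lambda_L$, and $G\ge0$. The triangle inequality in $L^2$ therefore gives $V(2L)\le16V(L)$. Consequently, for $0<h\le1$,

$$1\le h^2V(\xi(h))\le C.\tag{2.1}$$

Let $u(L)=\langle\cos\theta_0\rangle^0_L$, with $u(0)=1$. By Theorem 1.5(i), $u$ is nonincreasing and

$$u(n+|x|)\le\langle\cos\theta_x\rangle^0_n\le u(n-|x|)\qquad(x\in\Lambda_n).\tag{2.2}$$

**Proposition 2.1.** *For all $\beta>0$ and $L\ge1$, $\ u(L)\le C\sqrt{V(L)}/L^2$.*

**Proof.** We combine the classical Bogoliubov inequality [Me] with (1.1). Let $f(x)=\min\{1,2-|x|/L\}$ on $\Lambda_{2L}$, and let $\mathcal D=\sum_xf(x)\partial_{\theta_x}$. Since $f$ vanishes on the boundary, integration by parts gives $\langle\mathcal DF\rangle^0_{2L}=\langle F\,\mathcal DH\rangle^0_{2L}$ for smooth $F$.

Taking $F=\mathcal DH$ yields

$$\langle(\mathcal DH)^2\rangle^0_{2L}=\langle\mathcal D^2H\rangle^0_{2L}\le\beta\sum_{x\sim y}(f(x)-f(y))^2\le C.$$

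Now take $F=\sum_{x\in\Lambda_L}\sin\theta_x$. Then $\mathcal DF=M_L$, and $\langle F^2\rangle^0_{2L}\le V(L)$ by (1.1). By (2.2) and Cauchy–Schwarz,

$$|\Lambda_L|\,u(3L)\le\langle M_L\rangle^0_{2L}\le C\sqrt{V(L)}.$$

The claim follows from the monotonicity of $u$ and $V$; it is trivial for $L\le2$. ∎

Freezing $\partial\Lambda_L$ at $0$ raises the magnetization, and (1.1) bounds its derivative in $h$. Hence

$$m(h)\le\langle\cos\theta_0\rangle^0_{L,h}\le u(L)+\frac h2\sum_{y\in\Lambda_L}G(y).$$

Since $\frac12\sum_{y\in\Lambda_L}G(y)\le V(2L)/|\Lambda_L|$, we obtain for every $L\ge1$

$$m(h)\le C\,\frac{\sqrt{V(L)}+hV(L)}{L^2}.$$

Choose $L=\xi(h)$. By (2.1), this is the upper bound in Theorem 1.1. ∎

## 3. Proof of the lower bound

Removing the field outside $\Lambda_L$ lowers the expectation of $M_L$. In the zero-field state $M_L$ is symmetric, and (1.2) passes to infinite volume. Therefore

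$$|\Lambda_L|\,m(h)\ge\frac{\langle M_Le^{hM_L}\rangle}{\langle e^{hM_L}\rangle}=\frac{\langle M_L\sinh(hM_L)\rangle}{\langle e^{hM_L}\rangle}\ge hV(L)\,e^{-h^2V(L)/2}.$$

For $L=\xi(h)$, the right side is at least $c/h$ by (2.1). This completes the proof of Theorem 1.1. ∎

**Remark 3.1.** The constants in Theorem 1.1 depend only on an upper bound for $\beta$. The theorem thus also describes, uniformly as $\beta\nearrow\beta_c$, the crossover from linear response to the critical isotherm.

## 4. Crossing estimates

We use Wolff's embedded clusters [Wo] for the component perpendicular to the field. Put $s_x=|\sin\theta_x|$. Given $\theta$, open each edge $xy$ independently with probability

$$1-\exp\big(-2\beta\max\{\sin\theta_x\sin\theta_y,0\}\big).$$

Call the resulting bond configuration $\omega$, and write $\leftrightarrow$ for connection in $\omega$. We write $\mathbb P$ and $\mathbb E$, with the same indices as before, for the joint law.

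Given $s$, the signs $\sigma_x$ of $\sin\theta_x$ form an Ising model with couplings $\beta s_xs_y$, and $\omega$ is its FK representation (see [Gr]). Hence

$$\langle\sin\theta_x\sin\theta_y\rangle_{n,h}=\mathbb E_{n,h}[s_xs_y\mathbf 1_{x\leftrightarrow y}],\qquad \langle\sin\theta_x\rangle^{\pi/2}_{n,h}=\mathbb E^{\pi/2}_{n,h}[s_x\mathbf 1_{x\leftrightarrow\partial\Lambda_n}].\tag{4.1}$$

These identities also hold for nonconstant fields $h_z$.

The next lemma goes back to Chayes [Ch]; see also [DF]. We include a proof because we need it with fields.

**Lemma 4.1.** *Consider a finite box with field term $\sum_z(h_z\cos\theta_z+k_z\sin\theta_z)$, where $h_z,k_z\ge0$. The law of $(s,\omega)$ is positively associated. It is stochastically decreasing in each $h_z$ and increasing in each $k_z$.*

**Proof.** Put $t_x=\sqrt{1-s_x^2}$ and write $\cos\theta_x=\tau_xt_x$. Given $s$, the signs $\sigma$ and $\tau$ are independent ferromagnetic Ising models. Their couplings are $\beta s_xs_y$ and $\beta t_xt_y$, and their fields are $k_xs_x$ and $h_xt_x$.

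With respect to a product measure, $s$ has density proportional to $Z_\sigma(s)Z_\tau(t)$, the product of the two partition functions. By Griffiths' inequalities, for $x\ne y$,

$$\partial_{s_x}\partial_{s_y}\log Z_\sigma\ge0,\qquad \partial_{t_x}\partial_{t_y}\log Z_\tau\ge0 .$$

As $t_x$ is a decreasing function of $s_x$, the density satisfies the FKG lattice condition.

Represent the field $k$ by edges to a ghost vertex $\mathfrak g$. Given $s$, the FK configuration is positively associated, and its law increases with $s$. The pair is therefore positively associated.

For increasing $F(s,\omega)$ we now have

$$\partial_{k_z}\mathbb E F=\operatorname{Cov}(F,s_z\mathbf 1_{z\leftrightarrow\mathfrak g})\ge0,\qquad \partial_{h_z}\mathbb E F=\operatorname{Cov}\big(F,t_z\,\mathbb E[\tau_z\mid s]\big)\le0 .$$

The last inequality holds because $t_z\mathbb E[\tau_z\mid s]$ is decreasing in $s$, again by Griffiths. ∎

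Letting fields tend to infinity, we see that freezing spins at $\pi/2$ raises $(s,\omega)$ and freezing them at $0$ lowers it. Regions separated by frozen spins are independent. Infinite-volume inequalities below are obtained by applying these facts in a large free box and passing to the limit.

Set $T_h(x)=\langle\sin\theta_0\sin\theta_x\rangle_h$, so that $T_0=G/2$. By (1.1),

$$T_h(x)\le\langle\cos(\theta_0-\theta_x)\rangle_h-m(h)^2\le2T_h(x).\tag{4.2}$$

Lemma 4.1, (4.1) and the symmetry $\theta\mapsto\frac\pi2-\theta$ at zero field give $\mathbb E^{\pi/2}_{k,h}[s_0\mathbf 1_{0\leftrightarrow\partial\Lambda_k}]\le u(k)$. Freezing the boundaries of boxes around $0$ and $x$, we obtain

$$T_h(x)\le u(k)^2\qquad\text{whenever }|x|>2k.\tag{4.3}$$

**Lemma 4.2** (finite-size criterion). *Let $\varepsilon_0=8^{-81}$ and $h\ge0$. If $\mathbb P^{\pi/2}_{4L,h}[\Lambda_L\leftrightarrow\partial\Lambda_{4L}]<\varepsilon_0$, then*

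$$T_h(x)\le Cu(L)^2e^{-c|x|/L}\qquad\text{for all }|x|\ge3L.$$

**Proof.** By (4.3) we may assume $|x|\ge40L$. Call $z\in\mathbb Z^2$ *bad* if $2Lz+\Lambda_L\leftrightarrow2Lz+\partial\Lambda_{4L}$. Put $n=\lfloor|x|/2L\rfloor-3$ and $k=n-2$.

Suppose that $0\leftrightarrow x$. Divide the open path by $2L$ and round each coordinate. The resulting walk contains a self-avoiding path of $k$ sites in $\{3\le|z|\le n\}$ that starts on $\partial\Lambda_3$. The boxes $2Lz+\Lambda_{4L}$ of these sites avoid $\Lambda_L$ and $x+\Lambda_L$, so all these sites are bad.

There are at most $24\cdot4^k$ such paths. Each contains at least $k/81$ sites whose boxes are pairwise disjoint. Freeze at $\pi/2$ the boundaries of those boxes, of $\Lambda_L$, and of $x+\Lambda_L$. Then (4.1) gives

$$T_h(x)\le24\cdot4^k\,\varepsilon_0^{k/81}\,u(L)^2=24\cdot2^{-k}u(L)^2 .\qquad∎$$

The next lemma compares the two extreme boundary conditions. It is a form of Pfister's argument for the Mermin–Wagner theorem [Pf].

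**Lemma 4.3.** *Let $\partial\Lambda_{4L}\subset\Gamma\subset\Lambda_{4L}$, and let $\mathbb P^\alpha_\Gamma$ be the zero-field law on $\Lambda_{4L}$ with $\Gamma$ frozen at $\alpha$. Let $D\subset\Lambda_{4L}$ be at distance at least $L/2$ from $\Gamma$. For every event $A$ determined by the spins and edges in $D$,*

$$\mathbb P^0_\Gamma[A]\ge c\,\mathbb P^{\pi/2}_\Gamma[A]^2 .$$

**Proof.** Let $g(x)=\frac\pi2\min\{1,2\operatorname{dist}(x,D)/L\}$. Then $g=0$ on $D$ and $g=\pi/2$ on $\Gamma$. Moreover,

$$H(\theta)+H(\theta+2g)-2H(\theta+g)\le\beta\sum_{x\sim y}(g(x)-g(y))^2\le C .$$

The partition function does not depend on $\alpha$. The substitution $\theta\mapsto\theta+g$ therefore gives

$$\mathbb P^{\pi/2}_\Gamma[A]=\mathbb E^0_\Gamma[\mathbf 1_AY],\qquad Y=e^{H(\theta)-H(\theta+g)} .$$

We also have $\mathbb E^0_\Gamma[Y^2]\le e^C\,\mathbb E^0_\Gamma[e^{H(\theta)-H(\theta+2g)}]=e^C$. Cauchy–Schwarz concludes the proof. ∎

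We will use the following general RSW theorem.

**Theorem 4.4** (Köhler-Schindler and Tassion [KT]). *There is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. Take any positively associated bond percolation measure on $\mathbb Z^2$ that is invariant under the lattice symmetries. If $[-4n,4n]\times[-n,n]$ is crossed in the short direction with probability $p$, then it is crossed in the long direction with probability at least $\psi(p)$.*

**From now on $\beta\ge\beta_c$.** A *scale* is a number $2^j$ with $j\ge1$.

For a scale $L$, let $O_L$ be the event that $[-2L,2L]\times[L,2L]$ and its three rotations about the origin are all crossed in the long direction. On $O_L$ these crossings belong to one cluster, which meets every path from $\Lambda_L$ to $\partial\Lambda_{2L}$. Write $O_L(z)$ for the translate of $O_L$ by $z$.

**Lemma 4.5.** *For every scale $L$ and $\Gamma=\partial\Lambda_{L/2}\cup\partial\Lambda_{4L}$, one has $\mathbb P^0_\Gamma[O_L]\ge c$. Moreover, there is $\epsilon=\epsilon(\beta)\in(0,1)$ such that for all scales $r\le R$,*

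$$\mathbb P[\Lambda_r\leftrightarrow\partial\Lambda_R]\ge c\,(r/R)^{1-\epsilon}.\tag{4.4}$$

**Proof.** The criterion of Lemma 4.2 fails at $h=0$ for every $L$. Otherwise, by continuity, it would hold at some $\beta'>\beta_c$, where $G$ does not decay exponentially.

Thus $\mathbb P^{\pi/2}_{4L}[\Lambda_L\leftrightarrow\partial\Lambda_{2L}]\ge\varepsilon_0$. By Lemmas 4.3 and 4.1, this event has probability at least $c$ under $\mathbb P^0_{4L}$, and hence under $\mathbb P$. It forces a short crossing of one of the four rectangles. Theorem 4.4 and positive association give $\mathbb P[O_L]\ge c$. Hence $\mathbb P^{\pi/2}_\Gamma[O_L]\ge c$, and Lemma 4.3 proves the first claim.

For (4.4) we adapt the standard lowest-point argument from planar percolation. With probability at least $c$, the rectangle $[-2R,2R]\times[0,R]$ is crossed in the long direction. In that case some vertex of $S=\{0\}\times[0,R]$ is connected to $\partial\Lambda_{2R}$. Let $(0,y)$ be the lowest such vertex, and put $i=\lfloor y/r\rfloor$ and $z_i=(0,ir)$. Two things then hold.

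- The box $z_i+\Lambda_r$ is connected to $z_i+\partial\Lambda_R$.
- The event $O_k(z_i)$ fails for every $k=8^jr$ with $j\ge0$ and $2k\le ir$. Otherwise its bottom crossing would contain a lower vertex of $S$ connected to $\partial\Lambda_{2R}$.

Fix $i$, and freeze at $0$ the sets $z_i+\partial\Lambda_{k/2}$ and $z_i+\partial\Lambda_{4k}$ for these $k$. By the first claim, the second event has probability at most $C(i+1)^{-\epsilon}$, for some $\epsilon\in(0,1)$.

The first event is increasing and the second is decreasing. Summing over $0\le i\le R/r$ gives

$$c\le C\,(R/r)^{1-\epsilon}\,\mathbb P[\Lambda_r\leftrightarrow\partial\Lambda_R].\qquad∎$$

We next show that a cluster which reaches a box picks up a definite weight there. For a scale $r$, define

$$W_r=\sum_{y\in\Lambda_r}s_y\mathbf 1_{y\leftrightarrow\partial\Lambda_{2r}},\qquad a_r=r^2u(8r),\qquad A_r=O_r\cap\{W_r\ge a_r/2\}.$$

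The event $A_r$ is increasing and is determined in $\Lambda_{2r}$.

**Lemma 4.6.** *(i) For every scale $r$,*

$$\mathbb P^0_{4r}[A_r]\ge c\,\Big(\frac{a_r^2}{a_r^2+V(r)}\Big)^2 .$$

*(ii) Let $\nu$ be the model on $\Lambda_n$ with boundary angle $\pi/2$ and fields $0\le h_x\le h$. If $z+\Lambda_{4r}\subset\Lambda_{n-1}$, then*

$$\sum_{y\in z+\Lambda_r}\langle\sin\theta_y\rangle_\nu\ \ge\ \tfrac12a_r\ \mathbb P^0_{4r,h}[A_r]\ \nu[z+\Lambda_r\leftrightarrow\partial\Lambda_n].$$

**Proof.** (i) Work under $\mathbb P^{\pi/2}_{4r}$, and let $W'=\sum_{y\in\Lambda_r}s_y\mathbf 1_{y\leftrightarrow\partial\Lambda_{4r}}\le W_r$. This is the conditional expectation of $\sum_{y\in\Lambda_r}\sin\theta_y$ given $(s,\omega)$. By the symmetry $\theta\mapsto\frac\pi2-\theta$, (2.2) and (1.1), its mean is at least $a_r$ and its variance is at most $V(r)$.

The Paley–Zygmund inequality gives

$$\mathbb P^{\pi/2}_{4r}[W_r\ge a_r/2]\ge\frac{a_r^2}{4(a_r^2+V(r))}.$$

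Intersect with $O_r$, using positive association and Lemma 4.5. Then apply Lemma 4.3.

(ii) Suppose that the translate of $A_r$ by $z$ occurs and that $z+\Lambda_r\leftrightarrow\partial\Lambda_n$. Then every vertex counted by the translate of $W_r$ is connected to $\partial\Lambda_n$. By Lemma 4.1, the translate of $A_r$ has $\nu$-probability at least $\mathbb P^0_{4r,h}[A_r]$. The claim follows from (4.1) and positive association. ∎

To use this lemma we need $a_r^2\ge cV(r)$. We first obtain this at one well-chosen scale, in the spirit of the regular scales of [AD], and then propagate it.

**Proposition 4.7.** *For every scale $L$,*

$$V(L)\le Ca_L^2,\qquad \sum_{d=0}^{4L}u(d)\le C\,a_L/L .\tag{4.5}$$

*Consequently, $u(L)\asymp\sqrt{V(L)}/L^2$ for all integers $L\ge1$.*

**Proof.** Put $b_k=a_k/k=k\,u(8k)$, and note that $b_2>0$. In the sums below, $k$ runs over scales. By (4.3), $G(x)\le2u(8k)^2$ when $16k<|x|\le32k$. Together with the monotonicity of $u$, this gives for every scale $r$

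$$V(r)\le Cr^2\sum_{k\le r}b_k^2,\qquad \sum_{d=0}^{4r}u(d)\le C\sum_{k\le r}b_k .\tag{4.6}$$

Let $r$ maximize $b_kk^{-\epsilon/2}$ among the scales $k\le L$. Then (4.6) gives $V(r)\le Cr^2b_r^2=Ca_r^2$. By Lemma 4.6(i), $\mathbb P^0_{4r}[A_r]\ge c$.

Apply Lemma 4.6(ii) with $h=0$, $z=0$ and $n=16L$. By (2.2), its left side is at most $|\Lambda_r|u(8L)$. By (4.4) and Lemma 4.1, its right side is at least $ca_r(r/L)^{1-\epsilon}$. Hence

$$b_L\ge c\,(L/r)^{\epsilon}\,b_r\ge c\,(L/r)^{\epsilon/2}\,b_r\ge c\,(L/k)^{\epsilon/2}\,b_k\qquad\text{for every scale }k\le L .$$

Inserting this in (4.6) at scale $L$ proves (4.5). The last assertion follows from (4.5), the monotonicity of $u$ and $V$, and Proposition 2.1. ∎

## 5. Proof of the bounds on the mass

Write $\xi=\xi(h)$. The proof of Theorem 1.2 rests on two further lemmas. The first says that the field has a bounded effect up to scale $\xi$.

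**Lemma 5.1.** *Let $r$ be a scale. If $h=0$, or if $0<h\le1$ and $r\le4\xi$, then $\mathbb P^0_{4r,h}[A_r]\ge c$.*

The second bounds the torque exerted by the field, uniformly in its strength.

**Lemma 5.2.** *Let $\nu$ be the model on $\Lambda_{4R}$ with boundary angle $\pi/2$, field $h$ on $\Lambda_{3R}$, and no field elsewhere. For all $R\ge1$ and $h\ge0$,*

$$h\sum_{x\in\Lambda_{3R}}\langle\sin\theta_x\rangle_\nu\le C .$$

We first deduce the theorem. By (4.2), it suffices to estimate $T_h$. Let $r$ be the scale in $(\xi,2\xi]$. Theorem 1.1, (2.1) and Proposition 4.7 give

$$h\,a_r\ge c,\qquad u(\lfloor\xi/3\rfloor)\asymp u(16r)\asymp\sqrt{V(\xi)}/\xi^2\asymp m(h).\tag{5.1}$$

**Exponential decay.** Let $R=Kr$, where the integer $K\ge4$ will be chosen below, and let $\nu$ be as in Lemma 5.2. Consider the blocks $B=z+\Lambda_r$ with $z\in2r\mathbb Z^2\cap\Lambda_{2R}$. By Lemma 4.6(ii), Lemma 5.1 and (5.1),

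$$\nu[B\leftrightarrow\partial\Lambda_{4R}]\le Ch\sum_{y\in B}\langle\sin\theta_y\rangle_\nu .$$

The blocks cover $\Lambda_{2R}$ and lie in $\Lambda_{3R}$, and each vertex belongs to at most four of them. All the expectations $\langle\sin\theta_y\rangle_\nu$ are nonnegative. Lemma 5.2 therefore bounds the expected number of blocks connected to $\partial\Lambda_{4R}$ by a constant that does not depend on $K$.

On the other hand, a path from $\Lambda_R$ to $\partial\Lambda_{4R}$ meets at least $K/3$ blocks. Using Lemma 4.1 to restore the field outside $\Lambda_{3R}$, we get

$$\mathbb P^{\pi/2}_{4R,h}[\Lambda_R\leftrightarrow\partial\Lambda_{4R}]\le\nu[\Lambda_R\leftrightarrow\partial\Lambda_{4R}]\le C/K .$$

Fix $K=K(\beta)$ so that $C/K<\varepsilon_0$. Lemma 4.2 and (5.1) give $T_h(x)\le Cm(h)^2e^{-c|x|/\xi}$ for $|x|\ge3R$. For $\xi\le|x|<3R$, the same bound follows from (4.3) with $k=\lfloor\xi/3\rfloor$.

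**The reverse inequality.** Choose points $z_0=0,\dots,z_n=x$ with $n\le2+2|x|/r$, such that each step is parallel to an axis and has length at most $r$. If $O_r(z_j)$ and $O_r(z_{j+1})$ both occur, a long crossing of the first meets a perpendicular long crossing of the second.

Thus $0\leftrightarrow x$ as soon as all the events $O_r(z_j)$ occur, $0\leftrightarrow\partial\Lambda_{2r}$, and $x\leftrightarrow x+\partial\Lambda_{2r}$. By Lemmas 4.1 and 5.1, each $O_r(z_j)$ has $\mathbb P_h$-probability at least $c$. By translation invariance and Lemma 5.1 at scale $2r$,

$$\mathbb E_h[s_0\mathbf 1_{0\leftrightarrow\partial\Lambda_{2r}}]\ge\frac{\mathbb E_h[W_{2r}]}{|\Lambda_{2r}|}\ge c\,u(16r).$$

Now (4.1) and positive association give

$$T_h(x)\ge c\,u(16r)^2e^{-C|x|/r}.\tag{5.2}$$

With (5.1), this is the required lower bound.

**Comparison with $G$.** When $h=0$, the proof of (5.2) applies at every scale $r$. Take $r\in(|x|,2|x|]$, and use (4.3) for the opposite bound. By Proposition 4.7,

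$$G(x)\asymp u(|x|)^2\asymp V(|x|)/|x|^4\qquad(x\ne0).\tag{5.3}$$

Together with (5.1), this gives $m(h)\asymp\sqrt{G(\xi e_1)}$ and completes the proof of Theorem 1.2. ∎

We now prove the two lemmas.

**Proof of Lemma 5.1.** For $h=0$, combine Lemma 4.6(i) with (4.5).

For $h>0$, write $M=M_{4r}$. By Cauchy–Schwarz,

$$\mathbb P^0_{4r}[A_r]^2\le\mathbb P^0_{4r,h}[A_r]\ \langle e^{hM}\rangle^0_{4r}\ \langle e^{-hM}\rangle^0_{4r}.$$

All moments of $M$ are nonnegative by Theorem 1.5(i), so $\langle e^{-hM}\rangle^0_{4r}\le\langle e^{hM}\rangle^0_{4r}$. By (2.2), (4.5) and Proposition 2.1,

$$\langle M\rangle^0_{4r}\le Cr\sum_{d=0}^{4r}u(d)\le Ca_r\le C\sqrt{V(r)} .$$

Since $r\le4\xi$, we have $h^2V(4r)\le C$. The bound (1.2) now gives $\langle e^{hM}\rangle^0_{4r}\le C$, and the claim follows from the case $h=0$. ∎

**Proof of Lemma 5.2.** Let $\Phi(\alpha)$ be the logarithm of the partition function with boundary angle $\alpha$ and the given field. It is smooth and $2\pi$-periodic. Rotating every spin by $\alpha$ moves the dependence on $\alpha$ into the field term, so

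$$\Phi'(\pi/2)=-h\sum_{x\in\Lambda_{3R}}\langle\sin\theta_x\rangle_\nu .$$

Alternatively, rotate the spin at $x$ by $\alpha g(x)$, where $g(x)=\max\{0,|x|/R-3\}$. This leaves the field term unchanged and moves the dependence on $\alpha$ into $H(\theta+\alpha g)$. Differentiating twice and dropping a variance gives

$$\Phi''(\alpha)\ge-\beta\sum_{x\sim y}(g(x)-g(y))^2\ge-C .$$

By periodicity, $\Phi'$ vanishes somewhere in $[\frac\pi2-2\pi,\frac\pi2]$. Hence $\Phi'(\pi/2)\ge-2\pi C$. ∎

**Remark 5.3.** Two dimensions enter in two ways. A cutoff across an annulus has bounded Dirichlet energy, which is used in Proposition 2.1 and Lemmas 4.3 and 5.2. Planarity is needed only for the crossing and gluing arguments, and so plays no part in Theorem 1.1.

## 6. From the two-point function to the exponents

**Proof of Corollary 1.3.** By (2.1) and (5.3),

$$h^2\,\xi^4\,G(\xi e_1)\asymp1,$$

and $\xi\to\infty$ as $h\searrow0$.

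In case (i), the bound $V(L)\ge|\Lambda_L|/2$ and (5.3) imply $\eta\le2$. Hence $\xi=h^{-2/(4-\eta)+o(1)}$.

In case (ii), $h^2\xi^{15/4}(\log\xi)^{1/8}\asymp1$. Hence $\xi\asymp h^{-8/15}(\log\frac1h)^{-1/30}$.

In both cases, the magnetization is of order $1/(h\xi^2)$ by Theorem 1.1, and the mass is of order $1/\xi$ by Theorem 1.2. ∎

**Remark 6.1.** We do not prove that $\eta$ exists at any particular $\beta$. The numerical values $1/15$ and $8/15$ therefore rest on Theorem 1.4, whereas Theorems 1.1 and 1.2 and the relation (5.3) are unconditional.
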